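\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf Agnostic matrix completion with relative error $1+\varepsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matrix completion is usually analyzed by assuming that the matrix has low rank up to random or evenly spread noise. We study the agnostic problem, in which the $n\times n$ matrix $M$ is fixed and arbitrary, and the only randomness is in which entries are revealed. The goal is to approximate $M$ nearly as well as the best $\mu$-incoherent matrix of rank $r$. We construct an estimator of rank at most $2r$, computed by semidefinite programming, whose expected squared Frobenius error is at most $1+\varepsilon$ times the optimum plus $\eta\|M\|_F^2$. It uses $O(\mu nr\{\varepsilon^{-1}+\log(1/\eta)\})$ random entries and needs no condition on the residual or on the singular values. Lower bounds show that the dependence on both $\varepsilon$ and $\eta$ is optimal. Rank $r$ is attained with $\varepsilon^{-2}$ in place of $\varepsilon^{-1}$, and $O(\mu nr\log^2n)$ further entries remove the additive term. The main tool is a dimension-free bound for random matrices with an arbitrary variance profile.
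\end{abstract}

\section{Introduction}

\citet{CR09} showed that a low-rank matrix with incoherent singular vectors can be recovered from a small random subset of its entries. The noiseless problem is now well understood. For a $\mu$-incoherent $n\times n$ matrix of rank $r$, on the order of $\mu nr\log n$ entries are necessary \citep{CT10}; \citet{Chen15} proved that $O(\mu nr\log^2n)$ are sufficient, and \citet{Yan26} recently closed the gap. Data matrices, however, are rarely of low rank, and there are two ways to account for the residual. One is to model it as random noise. The other is to treat the whole matrix as fixed and arbitrary, and to ask for an approximation nearly as good as the best one in a low-rank class. We follow the second, agnostic, view.

The natural guarantee for a low-rank approximation is a relative error of $1+\varepsilon$. It is available when entire rows and columns can be read \citep{DMM08}, or when the matrix is positive semidefinite and the queries are chosen by the algorithm \citep{BCW20}. For independently sampled entries much less is known. The bounds of \citet{FS11}, \citet{KLT11} and \citet{NW12} contain an additive term governed by the size of the largest entry, which does not vanish with the residual. For an arbitrary residual of Frobenius norm $\Delta$, \citet{CP10} obtained an error of order $\sqrt n\,\Delta$, and the relative bounds of \citet{ZYJZ19} also grow as the sampled fraction decreases. \citet{KLLST23} reduced the error to $r^{3/2+o(1)}\Delta$, using $nr^{2+o(1)}$ entries up to logarithmic factors, and pointed out that no barrier to $O(\Delta)$ was known. \citet{HW14} reached a leading constant $1+o(1)$ up to an additive term, but they require the rows and entries of the residual to be evenly spread, and their sample size depends on a spectral gap and on a high power of $r$. To our knowledge, it has been open whether the factor $1+\varepsilon$ is attainable without conditions on the residual.

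We show that it is. Suppose that $K\mu nr$ entries are revealed on average, and let $\opt(M)$ be the smallest squared Frobenius distance from $M$ to a $\mu$-incoherent matrix of rank at most $r$. We construct an estimator $\hat M$ of rank at most $2r$ such that
\begin{equation}\label{eq:intro}
\E\|M-\hat M\|_F^2\le(1+C/K)\opt(M)+Ce^{-cK}\|M\|_F^2
\end{equation}
for every $M$, where $C$ and $c$ are absolute constants. The bound is informative even for constant $K$, where exact recovery is impossible. It extends to any output rank $k\ge r$, with $C/\sqrt K$ in place of $C/K$ when $k=r$, and to sampling proportional to leverage scores.

The main difficulty is that the residual may be concentrated on a few rows or entries, so that the sampling error is large in operator norm. We first replace the operator norm by a data-dependent norm in which the sampling error is small for every residual. We then minimize a convex objective that equals the expected loss of a randomized low-rank estimator. Up to a constant, this objective is linear in the unobserved matrix, so it can be estimated without bias. Finally, we show that neither $1/K$ nor the exponential term in \eqref{eq:intro} can be improved, apart from the constants.

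\section{Notation and Framework}

\subsection{Matrices, leverage scores and the reference class}

We write $\ip{\cdot}{\cdot}$ for the entrywise inner product, $\|\cdot\|$ for the Frobenius or Euclidean norm, and $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ for the operator and nuclear norms. For $L\in\R^{m\times n}$, let $P_L$ and $Q_L$ be the orthogonal projections onto its column and row spaces. Their diagonal entries are the leverage scores of $L$. Given an integer $r\ge1$ and known bounds $a\in(0,1]^m$ and $b\in(0,1]^n$, define
\[
\cL=\{L:\operatorname{rank}(L)\le r,\ (P_L)_{ii}\le a_i\text{ and }(Q_L)_{jj}\le b_j\text{ for all }i,j\},
\qquad \nu_{ij}=\max(a_i,b_j).
\]
The usual $\mu$-incoherent class has $a_i=\mu r/m$ and $b_j=\mu r/n$.

The target $M\in\R^{m\times n}$ is a fixed matrix on which we assume nothing. Our benchmark is
\[
\opt(M)=\min_{L\in\cL}\|M-L\|^2 .
\]
The minimum is attained because $\cL$ is closed. Indeed, if $L_t\to L$ and $P_{L_t}\to P$ along a subsequence, then $P_L\preceq P$, and likewise for the row spaces. If a best rank-$r$ approximation $M_r$ of $M$ belongs to $\cL$, then $\opt(M)=\|M-M_r\|^2$.

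\subsection{Sampling conditions}\label{sec:sampling}

We observe $M_{ij}$ for $(i,j)$ in a random set $\Omega$. Expectations refer to $\Omega$ and to the auxiliary randomization of the estimator.

\begin{condition}[Independent sampling]\label{c:ind}
Each position $(i,j)$ belongs to $\Omega$ independently with a known probability $p_{ij}$.
\end{condition}

\begin{condition}[Sampling budget]\label{c:bud}
For some $K\ge4$ and all $i,j$, we have $p_{ij}\ge1-\exp(-K\nu_{ij})$.
\end{condition}

Condition \ref{c:bud} holds if $p_{ij}\ge\min(1,K\nu_{ij})$. For the $\mu$-incoherent $n\times n$ class, it is met by uniform sampling with $K\mu nr$ expected entries. In general it asks for at most $K(n\sum_ia_i+m\sum_jb_j)$ expected entries, and corresponds to the leverage-based sampling of \citet{CBSW15}.

A \emph{batch with budget} $\kappa$ includes each position independently with probability $q_{ij}=1-\exp(-\kappa\nu_{ij})$. Independent batches with total budget at most $K$ can be generated from $\Omega$, much as in \citet{HW14}. To do so, thin $\Omega$ so that each position has the inclusion probability of the union of the batches. Then draw the vector of memberships of each retained position from its product law, conditioned on being nonzero.

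\section{Convex Estimation under Random Sampling of Entries}

\subsection{Difference estimators and their error}

Given a working approximation $X$ and a batch with budget $\kappa$ and indicators $\delta_{ij}$, we use the difference estimator from survey sampling \citep{SSW92}:
\begin{equation}\label{eq:diff}
\tilde M_{ij}=X_{ij}+\delta_{ij}(M_{ij}-X_{ij})/q_{ij}.
\end{equation}
Its error $\Xi=\tilde M-M$ has independent centered entries. Since $(1-q_{ij})/q_{ij}\le1/(\kappa\nu_{ij})$,
\begin{equation}\label{eq:var}
\mathcal V(\Xi):=\sum_{i,j}\nu_{ij}\Var(\Xi_{ij})\le\|M-X\|^2/\kappa .
\end{equation}
We know nothing about how this variance is distributed over the entries. We therefore need a set of directions along which $\Xi$ is controlled by $\mathcal V(\Xi)$ alone.

Let $\cW$ be the set of $W\in\R^{m\times n}$ that admit both of the factorizations
\[
W=FH,\quad\|F_{i\cdot}\|^2\le a_i,\quad\|H\|\le1;
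\qquad\quad
W^\top=GH',\quad\|G_{j\cdot}\|^2\le b_j,\quad\|H'\|\le1,
\]
where the row bounds hold for all $i$ and $j$, and the inner dimensions are arbitrary. The first factorization exists if and only if $W$ is the off-diagonal block of a positive semidefinite matrix whose upper block has diagonal at most $a$ and whose lower block has trace at most one. The second has the analogous description. Thus $\cW$ is convex, compact, symmetric and semidefinite representable, and it contains a neighborhood of zero. It is a relative of the max-norm ball of \citet{SS05}.

\begin{theorem}\label{t:noise}
If $\Xi$ has independent centered entries with finite variances, then
\[
\E\sup_{W\in\cW}\ip{\Xi}{W}^2\le53\,\mathcal V(\Xi).
\]
\end{theorem}

The bound has no dependence on the dimensions. Both factorizations are needed. With the first alone and $a_i=b_j=\nu$, a single column of random signs would give $m^2\nu$ on the left, while $\mathcal V(\Xi)=m\nu$.

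\subsection{A convex objective and unbiased rounding}

To control the rank, we use the convex function
\[
\varphi(Y)=\min\left\{\tr H:\begin{pmatrix}R&Y\\Y^\top&H\end{pmatrix}\succeq0,\ R\preceq I,\ \tr R\le r\right\},
\qquad v(Y)=\varphi(Y)-\|Y\|^2 .
\]
The function $\varphi$ is the squared spectral $r$-support norm \citep{MPS16,GG18}. The next lemma interprets $v(Y)$ as the variance of an unbiased low-rank version of $Y$; see \citet{Benzing19} for closely related rounding.

\begin{lemma}\label{l:round}
We have $v(Y)\ge0$, with equality if $\operatorname{rank}(Y)\le r$. For any integer $k\ge r$, a solution of the program for $\varphi(Y)$ yields a random matrix $Z$ of rank at most $k$ such that, for every $M$,
\[
\E\|M-Z\|^2=\|M-Y\|^2+(r/k)\,v(Y).
\]
\end{lemma}

Accordingly, for $\beta\in(0,1]$ we consider the objective
\begin{equation}\label{eq:F}
F_\beta(Y;M)=\|M-Y\|^2+(1-\beta)v(Y)=\|M\|^2-2\ip MY+\beta\|Y\|^2+(1-\beta)\varphi(Y).
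\end{equation}
It is strongly convex in $Y$, and it equals $\|M-L\|^2$ at every $L\in\cL$. Mixing a loss with its linearization to gain strong convexity is the idea behind Q-aggregation \citep{DRZ12}.

\subsection{Finite-sample properties of one update}

An update takes a current estimate $Y$, a working approximation $X$, a parameter $\beta$ and a new batch. We first fit relaxed projections to $Y$:
\[
P\in\operatorname*{arg\,min}_{0\preceq P\preceq I,\ P_{ii}\le a_i}\|(I-P)Y\|,
\qquad
Q\in\operatorname*{arg\,min}_{0\preceq Q\preceq I,\ Q_{jj}\le b_j}\|Y(I-Q)\|.
\]
Put $Y^\circ=Y-(I-P)Y(I-Q)$, and let $g$ be the norm with unit ball
\[
\{PA+BQ+4W:\ \|A\|\le1,\ \|B\|\le1,\ W\in\cW\}.
\]
With $\tilde M$ from \eqref{eq:diff}, the updated estimate is
\begin{equation}\label{eq:update}
Y^+=\operatorname*{arg\,min}_{Y'}\Big\{F_\beta(Y';\tilde M)+\frac\beta4\,g(Y'-Y^\circ)^2\Big\}.
\end{equation}

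\begin{theorem}\label{t:step}
Fix $X$, $Y$ and $\beta\in(0,1]$, and use a batch with budget $\kappa$. For every $M$ and every $L\in\cL$,
\[
\E\big\{F_\beta(Y^+;M)+\beta\|Y^+-L\|^2\big\}\le\|M-L\|^2+\frac\beta2\|Y-L\|^2+\frac{8000}{\beta\kappa}\|M-X\|^2 .
\]
\end{theorem}

The benchmark enters with coefficient one. Moreover, the squared distance to $L$ has coefficient $\beta$ on the left and only $\beta/2$ on the right, so these terms telescope over repeated updates.

\section{Relative-error Approximation}

\subsection{Two-phase estimator: construction and oracle inequality}

Fix an output rank $k\ge r$ and a deterministic starting matrix $X_0$, by default zero. Define
\[
\beta=\max\Big(1-\frac rk,\ \frac1{\sqrt K}\Big),
\qquad
\varepsilon_K=\frac1{\beta K}=\min\Big\{\frac k{(k-r)K},\ \frac1{\sqrt K}\Big\},
\]
where $k/0=\infty$. Every update below uses a new batch, as in the golfing scheme of \citet{Gross11}.

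In the first phase, let $T=\lfloor K/32000\rfloor$. For $t=1,\dots,T$, obtain $X_t$ from \eqref{eq:update} with $X=Y=X_{t-1}$, parameter $1$ in place of $\beta$, and budget $16000$.

In the second phase, let $S=\lceil\log_2K\rceil$ and $Y_0=X_T$. For $s=1,\dots,S$, obtain $Y_s$ from \eqref{eq:update} with $X=X_T$, $Y=Y_{s-1}$, parameter $\beta$, and budget $\kappa_s=(K/8)(3/4)^{S-s}$. Form the average
\[
\bar Y=\sum_{s=1}^Sw_sY_s,\qquad w_s=\frac{2^{s-1}}{2^S-1},
\]
and let $\hat M$ be the rounding of $\bar Y$ to rank $k$ from Lemma \ref{l:round}. Each phase uses a budget of at most $K/2$.

\begin{theorem}\label{t:main}
There are absolute constants $C,c>0$ such that, under Conditions \ref{c:ind} and \ref{c:bud}, the estimator $\hat M$ has rank at most $k$ and satisfies, for every $M\in\R^{m\times n}$,
\[
\E\|M-\hat M\|^2\le(1+C\varepsilon_K)\opt(M)+Ce^{-cK}\|M-X_0\|^2 .
\]
\end{theorem}

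Taking $k=2r$ and $X_0=0$ gives \eqref{eq:intro}, and taking $k=r$ gives the factor $1+C/\sqrt K$. The additive term can be absorbed into $\varepsilon\opt(M)$ whenever $\|M\|^2/\opt(M)$ is polynomially bounded in $n$. In that case $O(\mu nr(\log n+\varepsilon^{-1}))$ entries suffice for an approximation of rank $2r$ with relative error $1+\varepsilon$ in the $\mu$-incoherent $n\times n$ class.

The estimator needs no knowledge of $\opt(M)$ or of the singular values. It solves $O(K)$ semidefinite programs of size polynomial in $m+n$. As is customary for nuclear norm minimization, we take these to be solved exactly. We have not optimized the constants, and we do not match the running time of \citet{KLLST23}.

\subsection{Two-phase estimator: removing the additive term}

Theorem \ref{t:main} turns any polynomial-factor approximation $X_0$ into a nearly optimal one. Nuclear norm minimization provides such a starting matrix. Suppose that $p_{ij}=p$, and generate from $\Omega$ two independent samples, each with inclusion probability $p/2$. Let $X_0$ minimize $\|X\|_*$ subject to agreeing with $M$ on the first sample, and compute $\hat M$ from the second with $K=pn/(2\mu r)$.

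\begin{corollary}\label{c:pure}
Let $m=n\ge2$, $\mu\ge1$, $a_i=b_j=\mu r/n$, $k\ge r$ and $\varepsilon\in(0,1)$. There are absolute constants $C',c_1,c_2>0$ with the following property. If Condition \ref{c:ind} holds with
\[
p_{ij}=p\ge C'\,\frac{\mu r}{n}\Big[\log^2n+\min\Big\{\frac k{(k-r)\varepsilon},\ \frac1{\varepsilon^2}\Big\}\Big],
\]
then for every $M$ there is an event $\mathcal G$ of probability at least $1-c_1n^{-c_2}$ such that
\[
\E\big(\|M-\hat M\|^2\mid\mathcal G\big)\le(1+\varepsilon)\opt(M).
\]
If also $k=r$ and $M_r\in\cL$, then $\|M-\hat M\|^2\le(1+10\varepsilon)\|M-M_r\|^2$ with probability at least $0.9-c_1n^{-c_2}$.
\end{corollary}

Thus $O(\mu nr(\log^2n+\varepsilon^{-2}))$ uniformly random entries give a rank-$r$ approximation within a factor $1+\varepsilon$ of the truncated singular value decomposition, for every matrix whose leading singular vectors are incoherent. The term $\log^2n$ comes only from the starting matrix, and it exceeds the noiseless threshold by one logarithm.

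\section{Lower Bounds}

We now show that both error terms in \eqref{eq:intro} are needed, whatever the rank and the computational cost of the estimator.

\begin{theorem}\label{t:lower}
Let $a_i=b_j=\nu=1/N$ for an integer $N\le\min(m,n)$. Suppose that Condition \ref{c:ind} holds with $p_{ij}=p\in(0,1)$, and put $K=-N\log(1-p)$. Let $\hat M$ be any estimator, possibly randomized.
\begin{enumerate}
\item[(i)] There is a nonzero $M\in\cL$ with $\E\|M-\hat M\|^2\ge e^{-K}\|M\|^2$.
\item[(ii)] If $\nu\le p\le\sqrt\nu/4$, there is a nonzero $M$ with
\[
\E\|M-\hat M\|^2\ge\opt(M)+\frac{\|M\|^2}{16K}\ge\Big(1+\frac1{16K}\Big)\opt(M).
\]
\end{enumerate}
\end{theorem}

Here $K$ is the largest budget satisfying the inequality in Condition \ref{c:bud}. Part (i) is a version of the coupon collector bound of \citet{CT10}. For any given $K\ge4$, part (ii) applies to all sufficiently small $\nu$, and its excess $\|M\|^2/(16K)$ dominates the exponential term when $K$ is large. Hence the dependence on $K$ in Theorem \ref{t:main} is optimal, up to the constants, whenever $k/r$ is bounded away from one. For $k=r$ the upper bound has order $K^{-1/2}$ and the lower bound has order $K^{-1}$, and we do not know which is sharp.

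\section*{Supplementary material}

The supplementary material below contains the proofs of all the results. The only external result on matrix completion that they use is the dual certificate of \citet{Chen15}, which is needed for Corollary \ref{c:pure} alone.

\newpage
\setcounter{section}{0}\setcounter{lemma}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{A\arabic{section}}
\renewcommand{\thelemma}{A\arabic{lemma}}
\renewcommand{\theequation}{A\arabic{equation}}

\begin{center}\bf\LARGE Supplementary Material\end{center}

Appendix \ref{a:noise} proves the random matrix bound in Theorem \ref{t:noise}.

Appendix \ref{a:step} treats the rounding and a single update.

Appendix \ref{a:main} proves the upper bounds in Theorem \ref{t:main} and Corollary \ref{c:pure}.

Appendix \ref{a:lower} proves the lower bounds in Theorem \ref{t:lower}.

\section{Proof of Theorem \ref{t:noise}}\label{a:noise}

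\subsection{Lemmas}

The first lemma is the little Grothendieck inequality \citep[see][]{Pisier12}. We include its short proof.

\begin{lemma}\label{l:groth}
For any $A\in\R^{m\times n}$ and Euclidean vectors $f_1,\dots,f_m$ of norm at most one,
\[
\sum_j\Big\|\sum_iA_{ij}f_i\Big\|^2\le\frac\pi2\max_{x\in\{\pm1\}^m}\|A^\top x\|^2 .
\]
\end{lemma}

For the second lemma, fix $Z\in\R^{m\times n}$ and put $V_0=\sum_{i,j}\nu_{ij}Z_{ij}^2$. Call each row and each column a \emph{line}, and let its weight be the sum of $\nu_{ij}Z_{ij}^2$ over its entries. Order all the lines together by decreasing weight, breaking ties arbitrarily. Write $i\prec j$ if row $i$ precedes column $j$, and $j\prec i$ otherwise.

\begin{lemma}\label{l:signs}
Let $\epsilon_{ij}$ be independent uniform signs, and define
\[
S_1=\max_{x\in\{\pm1\}^m}\sum_j\Big(\sum_{i:\,i\prec j}x_i\sqrt{a_i}\,\epsilon_{ij}Z_{ij}\Big)^2,
\qquad
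S_2=\max_{y\in\{\pm1\}^n}\sum_i\Big(\sum_{j:\,j\prec i}y_j\sqrt{b_j}\,\epsilon_{ij}Z_{ij}\Big)^2 .
\]
Then $\E S_1$ and $\E S_2$ are at most $(6\log2)V_0$.
\end{lemma}

Ordering lines by their variances is familiar from \citet{LVY18}. The proof of Lemma \ref{l:signs} uses a potential with decreasing temperature, as in online learning \citep{ACG02}.

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{l:groth}]
Appending mutually orthogonal components to the $f_i$ can only increase the left side, so we may take them to be unit vectors. Let $\gamma$ be a standard Gaussian vector and $x_i=\operatorname{sign}\ip{\gamma}{f_i}$. Then $\E(x_i\gamma)=(2/\pi)^{1/2}f_i$. The coordinates of $\gamma$ are orthonormal random variables, so Bessel's inequality gives
\[
\frac2\pi\Big\|\sum_iA_{ij}f_i\Big\|^2=\Big\|\E\Big\{\Big(\sum_iA_{ij}x_i\Big)\gamma\Big\}\Big\|^2\le\E\Big(\sum_iA_{ij}x_i\Big)^2 .
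\]
Summing over $j$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:signs}]
By symmetry it is enough to treat $S_1$. Lines of weight zero contain only zeros and can be deleted. Let $\omega_1\ge\dots\ge\omega_J>0$ be the remaining weights. Put $\xi_j(x)=\sum_{i\prec j}x_i\sqrt{a_i}\,\epsilon_{ij}Z_{ij}$, and let $\sigma_\ell(x)$ be the sum of $\xi_j(x)^2$ over the columns among the first $\ell$ lines. It depends on $x$ only through the rows among those lines. For $\theta>0$, define
\[
\Phi_\ell(\theta)=\theta\log\sum_x\exp\{\sigma_\ell(x)/\theta\},
\]
where $x$ ranges over the sign vectors of those rows. Then $\Phi_0=0$ and $S_1\le\Phi_J(\theta)$. Also, $\Phi_\ell(\theta)$ is nondecreasing in $\theta$, since $(\sum_xz_x^{1/\theta})^\theta$ is nondecreasing in $\theta$ for positive numbers $z_x$.

First, suppose that line $\ell$ is a row. The number of sign vectors doubles and $\sigma_\ell=\sigma_{\ell-1}$. Hence
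\[
\Phi_\ell(4\omega_\ell)=\Phi_{\ell-1}(4\omega_\ell)+4\omega_\ell\log2 .
\]

Second, suppose that line $\ell$ is column $j$. For fixed $x$, the variable $\xi_j(x)$ is independent of the earlier columns. It is a weighted sum of independent signs whose squared coefficients sum to at most $\omega_\ell$. With $\gamma$ an independent standard Gaussian variable,
\[
\E\exp\{\xi_j(x)^2/(4\omega_\ell)\}=\E\exp\{\gamma\,\xi_j(x)/(2\omega_\ell)^{1/2}\}\le\E\exp(\gamma^2/4)=\sqrt2 .
\]
Jensen's inequality, applied conditionally on the earlier columns, gives
\[
\E\Phi_\ell(4\omega_\ell)\le\E\Phi_{\ell-1}(4\omega_\ell)+2\omega_\ell\log2 .
\]

Finally, $\Phi_{\ell-1}(4\omega_\ell)\le\Phi_{\ell-1}(4\omega_{\ell-1})$ for $\ell\ge2$, so these bounds can be chained. The row weights sum to $V_0$, and so do the column weights. It follows that $\E S_1\le(4\log2+2\log2)V_0$.
\end{proof}

\subsection{Proof of the theorem}

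\begin{proof}[Proof of Theorem \ref{t:noise}]
Write $\rho(A)=\sup_{W\in\cW}\ip AW$, which is a norm. Let $\Xi'$ be an independent copy of $\Xi$, and put $Z=\Xi-\Xi'$. The entries of $Z$ are independent and symmetric. Jensen's inequality therefore gives $\E\rho(\Xi)^2\le\E\rho(A)^2$, where $A_{ij}=\epsilon_{ij}Z_{ij}$.

Condition on $Z$, and write $A=A_1+A_2$, where $A_1$ keeps the entries with $i\prec j$ and $A_2$ keeps the others. For $W\in\cW$, the first factorization and Lemma \ref{l:groth} with $f_i=F_{i\cdot}/\sqrt{a_i}$ give
\[
\ip{A_1}{W}^2\le\|F^\top A_1\|^2\le(\pi/2)S_1 .
\]
The second factorization gives $\ip{A_2}{W}^2\le(\pi/2)S_2$ in the same way. Thus $\rho(A)^2\le\pi(S_1+S_2)$. By Lemma \ref{l:signs} and the identity $\E V_0=2\mathcal V(\Xi)$,
\[
\E\rho(\Xi)^2\le(24\pi\log2)\,\mathcal V(\Xi)\le53\,\mathcal V(\Xi).\qedhere
\]
\end{proof}

\section{Proofs of Lemma \ref{l:round} and Theorem \ref{t:step}}\label{a:step}

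\subsection{Proof of Lemma \ref{l:round}}

\begin{proof}
The program for $\varphi(Y)$ is feasible, and its minimum is attained by compactness. Let $R=\sum_l\pi_lu_lu_l^\top$ be optimal, with orthonormal $u_l$, $\pi_l\in(0,1]$ and $\sum_l\pi_l\le r$. By the Schur complement criterion, the columns of $Y$ lie in the range of $R$, and the optimal $H$ is $Y^\top R^\dagger Y$. With $y_l=Y^\top u_l$, we thus have
\[
Y=\sum_lu_ly_l^\top,\qquad v(Y)=\sum_l(\pi_l^{-1}-1)\|y_l\|^2\ge0 .
\]
If $\operatorname{rank}(Y)\le r$, then $R=P_Y$ and $H=Y^\top Y$ are feasible, so $v(Y)=0$.

Let $\theta=r/k$ and $\tilde\pi_l=\pi_l/\{\theta+(1-\theta)\pi_l\}$. Then
\[
\tilde\pi_l\le1,\qquad\sum_l\tilde\pi_l\le r/\theta=k,\qquad\tilde\pi_l^{-1}-1=\theta(\pi_l^{-1}-1).
\]
We select indices by systematic sampling \citep{Madow49}. Place consecutive half-open intervals of lengths $\tilde\pi_l$ in $[0,k)$, and select those that meet $\tau+\mathbb Z$, where $\tau$ is uniform on $[0,1)$. The selection indicators $I_l$ satisfy $\E I_l=\tilde\pi_l$ and $\sum_lI_l\le k$. Therefore $Z=\sum_l(I_l/\tilde\pi_l)u_ly_l^\top$ has rank at most $k$ and mean $Y$. Since the $u_l$ are orthonormal,
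\[
\E\|Z-Y\|^2=\sum_l(\tilde\pi_l^{-1}-1)\|y_l\|^2=\theta\,v(Y).
\]
The decomposition into squared bias and variance completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:step}}

We begin with two properties of the norm $g$. Both use the bound $\|Pe_i\|^2=(P^2)_{ii}\le P_{ii}\le a_i$ and its analogue for $Q$.

\begin{lemma}\label{l:local}
Every $L\in\cL$ satisfies $g(L-Y^\circ)\le\|L-Y\|$.
\end{lemma}

\begin{proof}
Put $D=L-Y$ and $d=\|D\|$. The matrix $P_L$ is feasible in the program defining $P$, so
\[
\|(I-P)Y\|\le\|(I-P_L)Y\|=\|(I-P_L)D\|\le d .
\]
Since $\|I-P\|_{\rm op}\le1$, it follows that $\|(I-P)L\|\le2d$. Likewise, $\|L(I-Q)\|\le2d$. Expanding the definition of $Y^\circ$ gives
\[
L-Y^\circ=PD+\{(I-P)D\}Q+W_0,\qquad W_0=(I-P)L(I-Q),
\]
where $D$ and $(I-P)D$ have norm at most $d$. It remains to check that $W_0\in4d\,\cW$. We have
\[
W_0=\{(I-P)P_L\}\{L(I-Q)\},\qquad W_0^\top=\{(I-Q)Q_L\}\{(I-P)L\}^\top .
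\]
Row $i$ of $(I-P)P_L$ has norm at most $\|P_Le_i\|+\|Pe_i\|\le2\sqrt{a_i}$. Similarly, row $j$ of $(I-Q)Q_L$ has norm at most $2\sqrt{b_j}$. Both right factors have norm at most $2d$, as required.
\end{proof}

\begin{lemma}\label{l:dual}
Let $g^*$ be the dual norm of $g$. The error $\Xi$ of \eqref{eq:diff} satisfies $\E g^*(\Xi)^2\le1000\,\|M-X\|^2/\kappa$.
\end{lemma}

\begin{proof}
From the form of the unit ball,
\[
g^*(\Xi)=\|P\Xi\|+\|\Xi Q\|+4\sup_{W\in\cW}\ip\Xi W .
\]
By independence, $\E\|P\Xi\|^2=\sum_{i,j}\|Pe_i\|^2\Var(\Xi_{ij})\le\mathcal V(\Xi)$, and the same bound holds for $\E\|\Xi Q\|^2$. Theorem \ref{t:noise} and Minkowski's inequality give
\[
\E g^*(\Xi)^2\le(2+4\sqrt{53})^2\,\mathcal V(\Xi)\le1000\,\mathcal V(\Xi).
\]
The claim now follows from \eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:step}]
Let $J$ be the objective in \eqref{eq:update}. Put $\lambda=\beta/4$, $g_L=g(L-Y^\circ)$ and $g_+=g(Y^+-Y^\circ)$. By \eqref{eq:F}, the function $J-\beta\|\cdot\|^2$ is convex. Since $Y^+$ minimizes $J$,
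\[
J(Y^+)+\beta\|Y^+-L\|^2\le J(L).
\]
Again by \eqref{eq:F}, $F_\beta(Y';\tilde M)$ differs from $F_\beta(Y';M)-2\ip\Xi{Y'}$ by a term that does not depend on $Y'$. Also, $v(L)=0$. Hence
\[
F_\beta(Y^+;M)+\beta\|Y^+-L\|^2\le\|M-L\|^2+2\ip\Xi{Y^+-L}+\lambda g_L^2-\lambda g_+^2 .
\]
The inner product satisfies
\[
2\ip\Xi{Y^+-L}\le2g^*(\Xi)(g_++g_L)\le\lambda g_+^2+\lambda g_L^2+2g^*(\Xi)^2/\lambda .
\]
Combining the last two displays with Lemma \ref{l:local} gives
\[
F_\beta(Y^+;M)+\beta\|Y^+-L\|^2\le\|M-L\|^2+\frac\beta2\|Y-L\|^2+\frac8\beta\,g^*(\Xi)^2 .
\]
Taking expectations and applying Lemma \ref{l:dual} finishes the proof.
\end{proof}

\section{Proofs of Theorem \ref{t:main} and Corollary \ref{c:pure}}\label{a:main}

Throughout this appendix, $L\in\cL$ attains $\opt(M)$ and $\Delta=\|M-L\|$.

\subsection{Proof of Theorem \ref{t:main}}

\begin{proof}
The batches are independent, so Theorem \ref{t:step} applies to each update conditionally on the earlier ones.

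First, put $u_t=\E(\|M-X_t\|^2+\|X_t-L\|^2)$. With parameter $1$ and budget $16000$, Theorem \ref{t:step} gives $u_t\le\Delta^2+u_{t-1}/2$. Since $u_0\le3\|M-X_0\|^2+2\Delta^2$,
\begin{equation}\label{eq:phase1}
u_T\le2\Delta^2+2^{-T}u_0\le4\Delta^2+6\cdot2^{-K/32000}\|M-X_0\|^2 .
\end{equation}

Second, put $f_s=\E F_\beta(Y_s;M)$, $d_s=\E\|Y_s-L\|^2$ and $e=\E\|M-X_T\|^2$, so that $d_0+e=u_T$. Theorem \ref{t:step} gives
\[
f_s+\beta d_s\le\Delta^2+\frac\beta2d_{s-1}+\frac{8000\,e}{\beta\kappa_s}\qquad(s=1,\dots,S).
\]
Multiply by $w_s$ and sum over $s$. The weights sum to one and satisfy $w_s/2=w_{s-1}$, so the terms $d_1,\dots,d_{S-1}$ cancel. Furthermore, $w_1/2\le2^{-S}\le1/K$ and $w_s\le2^{s-S}$. The latter bound gives
\[
\sum_{s=1}^S\frac{w_s}{\kappa_s}\le\frac8K\sum_{j\ge0}\Big(\frac23\Big)^j=\frac{24}K .
\]
By the convexity of $F_\beta(\cdot\,;M)$,
\begin{equation}\label{eq:phase2}
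\E F_\beta(\bar Y;M)\le\sum_{s=1}^Sw_sf_s\le\Delta^2+\frac{\beta d_0}K+\frac{192000\,e}{\beta K}\le\Delta^2+192000\,\varepsilon_Ku_T .
\end{equation}

Third, by Lemma \ref{l:round}, the expected loss of $\hat M$ given $\bar Y$ is $\|M-\bar Y\|^2+(r/k)v(\bar Y)$. If $\beta=1-r/k$, this equals $F_\beta(\bar Y;M)$. Otherwise $\beta=K^{-1/2}=\varepsilon_K\le1/2$. In that case $r/k\le1\le(1+2\beta)(1-\beta)$, so the expected loss is at most $(1+2\varepsilon_K)F_\beta(\bar Y;M)$. In both cases, \eqref{eq:phase2} yields
\[
\E\|M-\hat M\|^2\le(1+2\varepsilon_K)\big(\Delta^2+192000\,\varepsilon_Ku_T\big).
\]
Substituting \eqref{eq:phase1} and using $\varepsilon_K\le1/2$ proves the theorem with $c=(\log2)/32000$.
\end{proof}

\subsection{Proof of Corollary \ref{c:pure}}

For $L\ne0$, let $L=U\Sigma V^\top$ be its compact singular value decomposition. Define $\cT^\perp(A)=(I-P_L)A(I-Q_L)$ and $\cT(A)=A-\cT^\perp(A)$. Let $\Pi$ be the operator that sets to zero the entries outside the first sample, whose inclusion probability is $q=p/2$. We use the following result from the proof of Theorem 1 in \citet{Chen15}.

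\begin{lemma}[\citealp{Chen15}]\label{l:chen}
There are absolute constants $c_0,c_1,c_2>0$ with the following property. Suppose that all the leverage scores of the fixed nonzero $n\times n$ matrix $L$ are at most $\nu$, and that $q\ge c_0\nu\log^2(2n)$. Then, with probability at least $1-c_1n^{-c_2}$, the operator $q^{-1}\cT\Pi\cT-\cT$ has norm at most $1/2$, and there is a matrix $\Lambda=\Pi(\Lambda)$ such that
\[
\|\cT(\Lambda)-UV^\top\|\le1/(4n),\qquad\|\cT^\perp(\Lambda)\|_{\rm op}\le1/2 .
\]
\end{lemma}

\begin{proof}[Proof of Corollary \ref{c:pure}]
First, we show that $\|M-X_0\|\le34n\Delta$ on an event $\mathcal G$ determined by the first sample. The argument follows \citet{CP10}. Since $M$ is feasible in the program for $X_0$,
\begin{equation}\label{eq:nuc}
\|X_0\|_*\le\|M\|_*\le\|L\|_*+\sqrt n\,\Delta .
\end{equation}
If $L=0$, this already proves the claim, with $\mathcal G$ the sure event. Otherwise, let $\mathcal G$ be the event in Lemma \ref{l:chen} with $\nu=\mu r/n$. For large $C'$ the lemma applies, and $q\ge1/n$.

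Put $D=X_0-L$, $\alpha=\|\cT(D)\|$ and $\zeta=\|\cT^\perp(D)\|_*$. The subgradient inequality for the nuclear norm gives $\|X_0\|_*\ge\|L\|_*+\ip{UV^\top}{D}+\zeta$. On $\mathcal G$, we have $\|\Lambda\|\le2\sqrt n$. Since $\Pi(D)=\Pi(M-L)$,
\[
\ip{UV^\top}{D}=\ip\Lambda{M-L}-\ip{\cT(\Lambda)-UV^\top}{\cT(D)}-\ip{\cT^\perp(\Lambda)}{\cT^\perp(D)}\ge-2\sqrt n\,\Delta-\frac\alpha{4n}-\frac\zeta2 .
\]
Together with \eqref{eq:nuc}, this gives $\zeta/2\le3\sqrt n\,\Delta+\alpha/(4n)$. The operator bound in Lemma \ref{l:chen} gives
\[
\alpha/\sqrt{2n}\le\sqrt{q/2}\,\alpha\le\|\Pi\cT(D)\|\le\Delta+\zeta .
\]
For $n\ge2$, it follows that $\alpha/(4n)\le(\Delta+\zeta)/4$. Hence $\zeta\le13\sqrt n\,\Delta$ and $\alpha\le20n\Delta$, so that $\|M-X_0\|\le\Delta+\alpha+\zeta\le34n\Delta$.

Second, we apply Theorem \ref{t:main} to the second sample, conditionally on the first. This gives
\[
\E\big(\|M-\hat M\|^2\mid\mathcal G\big)\le\big\{1+C\varepsilon_K+C(34n)^2e^{-cK}\big\}\Delta^2 .
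\]
For large $C'$, the lower bound on $p$ makes each of the last two terms in braces at most $\varepsilon/2$.

Finally, if $k=r$ and $M_r\in\cL$, then $\|M-\hat M\|^2-\Delta^2$ is nonnegative by the Eckart--Young theorem. Its mean given $\mathcal G$ is at most $\varepsilon\Delta^2$, and Markov's inequality proves the last assertion.
\end{proof}

\section{Proof of Theorem \ref{t:lower}}\label{a:lower}

\begin{proof}
In both parts we draw $M$ from a prior, independently of $\Omega$, and bound the Bayes risk. The matrix $M$ vanishes outside a fixed $N\times N$ block, and its entries in the block are $\pm1$, so $\|M\|^2=N^2$. Let $u_1,\dots,u_N$ be independent uniform signs. Any multiple of $u\mathbf 1^\top$ placed in this block belongs to $\cL$.

For (i), take $M=u\mathbf 1^\top$ in the block. Each row of the block is entirely unobserved with probability $(1-p)^N=e^{-K}$. Its entries then have posterior variance one. The Bayes risk is therefore at least $e^{-K}N^2$, and some $M$ in the support of the prior has at least this risk.

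For (ii), put $h^2=\nu/(4p)\le1/4$. Given $u$, let the entries $M_{ij}$ in the block be independent signs with means $hu_i$. Comparison with $hu\mathbf 1^\top$ shows that
\begin{equation}\label{eq:optbound}
\E\opt(M)\le N^2(1-h^2).
\end{equation}
Let $\bar u_i$ be the posterior mean of $u_i$. It depends only on the observed entries in row $i$ of the block. An unobserved entry $M_{ij}$ has posterior variance $1-h^2\bar u_i^2$.

Suppose that $t$ entries of that row are observed. They are independent given $u_i$. Each has mutual information at most $h^2$ with $u_i$, because the Kullback--Leibler divergence is bounded by the $\chi^2$ divergence. Their joint mutual information with $u_i$ is thus at most $th^2$, and Pinsker's inequality gives $\E(\bar u_i^2\mid\Omega)\le2th^2$. Given $(i,j)\notin\Omega$, the mean of $t$ is at most $pN$. Hence
\[
\E\{\bar u_i^2\mid(i,j)\notin\Omega\}\le2pNh^2=1/2 .
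\]
The assumption $p\le\sqrt\nu/4$ is equivalent to $p\le h^2/4$. The Bayes risk is therefore at least
\[
N^2(1-p)(1-h^2/2)\ge N^2(1-3h^2/4).
\]
By \eqref{eq:optbound}, some $M$ in the support of the prior has risk at least
\[
\opt(M)+N^2h^2/4=\opt(M)+\frac{\nu}{16p}\|M\|^2 .
\]
Since $K\ge p/\nu$ and $\opt(M)\le\|M\|^2$, both inequalities in (ii) follow.
\end{proof}

\end{document}
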